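\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}

\def\P{\mathbb{P}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\def\E{\mathbb{E}}
\def\O{\mathcal{O}}
\def\Per{\operatorname{Per}}
\def\Fix{\operatorname{Fix}}
\def\Gal{\operatorname{Gal}}
\def\Re{\operatorname{Re}}
\renewcommand{\phi}{\varphi}
\renewcommand{\bar}[1]{\overline{#1}}
\renewcommand{\tilde}[1]{\widetilde{#1}}

\title[Dynatomic representations of rational maps]{Dynatomic Galois representations of rational maps over finitely generated fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $K$ be a finitely generated field of characteristic $0$. The absolute Galois group of $K$ acts on the periodic points of a rational map $f\in K(z)$, and the action commutes with $f$. We prove a dynamical analogue of Faltings' isogeny theorem: if two non-exceptional maps $f,g$ give isomorphic actions, then $f\times g$ has a periodic curve dominating both factors of $\P^1\times\P^1$. We show first that the action determines the multipliers of all cycles, and then that the conclusion holds for any two non-exceptional complex maps with the same multipliers.
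\end{abstract}
\maketitle

\section{Introduction}

The isogeny theorem, conjectured by Tate and proved by Faltings \cite{faltings}, says that the Galois action on the torsion points of an abelian variety over a number field determines the variety up to isogeny. In arithmetic dynamics the abelian variety is replaced by a rational map $f\in K(z)$ of degree at least $2$, and the torsion points by the set $\Per(f)\subset\P^1(\bar K)$ of periodic points; see \cite{trends} for this dictionary and the problems it suggests. The group $G_K=\Gal(\bar K/K)$ acts on $\Per(f)$ by permutations commuting with $f$. This action is the \emph{dynatomic representation} of $f$, and the isogeny problem asks how much of $f$ it remembers.

It does not remember the conjugacy class. For $U,V\in K(z)$, the map $V$ is an isomorphism from the dynatomic representation of $U\circ V$ to that of $V\circ U$. The part of an isogeny is played by a correspondence. We say that $f$ and $g$ are \emph{intertwined} if some irreducible curve in $\P^1\times\P^1$ over $\bar K$ dominates both factors and is periodic under $f\times g$. We call a map \emph{exceptional} if it comes from an algebraic group, that is, if it is conjugate to $z^{\pm d}$, to a Chebyshev polynomial up to sign, or to a Latt\`es map. Our main result is an isogeny theorem for all other maps.

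\begin{theorem}\label{main}
Let $K$ be a finitely generated field of characteristic $0$, and let $f,g\in K(z)$ be non-exceptional maps of degree at least $2$. If there is a $G_K$-equivariant bijection $\iota:\Per(f)\to\Per(g)$ with $\iota\circ f=g\circ\iota$, then $f$ and $g$ are intertwined.
\end{theorem}

For $f$ of degree $d$, let $\Lambda_n(f)$ be the multiset of the $d^n+1$ multipliers of $f^n$ at its fixed points, counted with multiplicity. Theorem \ref{main} is the combination of an arithmetic statement and a statement about complex maps.

\begin{theorem}\label{galois}
Let $K$ be as above and let $f,g\in K(z)$ have degree at least $2$. If a bijection $\iota$ as in Theorem \ref{main} exists, then $\Lambda_n(f)=\Lambda_n(g)$ for every $n$.
\end{theorem}

\begin{theorem}\label{spectrum}
Let $f,g\in\C(z)$ be non-exceptional maps of degree $d\geq2$. If $\Lambda_n(f)=\Lambda_n(g)$ for infinitely many $n$, then $f$ and $g$ are intertwined.
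\end{theorem}

Over $\bar\Q$ we prove more. Unless $f$ and $g$ are intertwined, $\Lambda_n(f)$ and $\Lambda_n(g)$ have only $n^{O(1)}d^{n/2}$ entries in common (Theorem \ref{overlap}).

The closest earlier work concerns the multipliers. McMullen \cite{mcmullen} proved that, outside the flexible Latt\`es families, the sequence $(\Lambda_n(f))_n$ determines $f$ up to finitely many conjugacy classes. Ji and Xie \cite{JXinj} proved that it determines a general $f$ up to conjugacy. A step in their proof is that two non-isotrivial one-parameter families with infinitely many simultaneously postcritically finite members are intertwined. Theorem \ref{spectrum} applies to each individual pair, including pairs that do not move in any family. Pakovich \cite{pakovich} has asked whether all coincidences outside the Latt\`es case come from repeated exchanges of $U\circ V$ with $V\circ U$. That conclusion is finer than ours, and we do not prove it.

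Here is the idea of the proofs. At a prime $p$ of good reduction, a fixed point with nonzero multiplier $\lambda$ is surrounded by points whose period is divisible by $p$ exactly once. They are the roots of an Eisenstein polynomial, so $f$ acts on each of them as some element of inertia does, and $\lambda$ modulo $p$ is the value of a tame character on that element. This gives Theorem \ref{galois}.

For Theorem \ref{spectrum}, suppose that $x$ and $y$ are algebraic points of period $n$ for $f$ and $g$ with the same multiplier $\lambda$. We compute the covariance of $\log|f'(x)|$ and $\log|\lambda|$ over the Galois conjugates of $(x,y)$ in two ways. Expanding $\log|\lambda|$ along the cycle of $x$ gives the asymptotic variance of $\log|f'|$, which is nonzero by a theorem of Zdunik \cite{zdunik}. Expanding it along the cycle of $y$ gives $n$ terms. Each of them is at most $n^{-2}$, unless one of the points $(x,g^j(y))$ lies on an auxiliary curve of degree $n^{O(1)}$. Most of the work goes into showing that such a curve carries only $n^{O(1)}$ preperiodic points when $f$ and $g$ are not intertwined.

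The equidistribution estimates that we need follow the variational method of Szpiro, Ullmo and Zhang \cite{SUZ} and Yuan \cite{yuan}. Quantitative results of this type are due to Favre and Rivera-Letelier \cite{FRL} on the line, to Baker and Masser \cite{BM} on tori, and to Yap \cite{yap} for polarized dynamical systems. We prove our estimates from scratch, since we also need one that is uniform over curves of growing degree. The finiteness of the set of preperiodic points on such a curve is due to Ghioca, Nguyen and Ye \cite{GNY}; see Mavraki and Schmidt \cite{MavSch} for uniformity in families. Our bound is polynomial in the degree, and it rests on the local rigidity theorem of Ji and Xie \cite{JXloc}. Equidistribution of Galois orbits was applied to multipliers earlier by Huguin \cite{huguin} and by Ji, Xie and Zhang \cite{JXZ}.

\subsection{Outline of the paper}
Section \ref{background} collects the facts about rational maps that we use. Section \ref{ramsect} describes the action of inertia near a fixed point and proves Theorem \ref{galois}. In Section \ref{volsect} we construct small sections by estimating volumes, and in Section \ref{equisect} we deduce equidistribution on $\P^1\times\P^1$ and on curves in it. Section \ref{curvesect} bounds the number of preperiodic points on a curve. Section \ref{mainsect} contains the covariance computation and the proofs of Theorems \ref{spectrum} and \ref{main}.

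\subsection{Notation and conventions}
Implied constants, and exponents called $A$, $A_0$ or $A_1$, depend only on the maps and the ground field. We write $\mu(\phi)$ for $\int\phi\,d\mu$.

We give $\P^1(\C)$ the metric $|dz|/(1+|z|^2)$, and write $f^\#$ for the norm of the derivative of $f$ in this metric. A \emph{unitary coordinate} at $x$ is one obtained from $z$ by a rotation taking $x$ to $0$. We normalize $dd^c\log|z|^2=\delta_0$ and put
\[\omega=dd^c\log(1+|z|^2)=\frac{d\mathrm{Area}}{\pi(1+|z|^2)^2}.\]
The $C^2$ norm of a real function is written $\|\Phi\|$.

Let $X=\P^1\times\P^1$, with projections $\pi_1,\pi_2$. Curves in $X$ are reduced and may be reducible. The \emph{degree} of a curve is the larger of the two degrees of its bihomogeneous equation. A curve $Y$ is \emph{non-fibral} if none of its geometric components is a fiber of $\pi_1$ or $\pi_2$. For a function $\Phi$ on the normalization $\tilde Y(\C)$, we let $\|\Phi\|$ be the infimum of those $M$ such that $\Phi$ is locally the pullback of a function on $X(\C)$ of norm at most $M$. A point of $X$ is \emph{preperiodic} if it is so for $f\times g$.

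\section{Rational maps}\label{background}

\subsection{Periodic points}\label{perpts}
Let $f$ be a complex rational map of degree $d\geq2$. It has finitely many non-repelling cycles. A fixed point of $f^n$ is multiple exactly when its multiplier is $1$, and its multiplicity is then bounded independently of $n$ \cite{milnorbook}. Hence $f^n$ has $d^n+O(1)$ simple fixed points and $O(1)$ others. The symmetric functions of $\Lambda_n(f)$ are regular functions, defined over $\Q$, on the space of maps of degree $d$ \cite[\S4.5]{silverman}.

The exceptional maps are the postcritically finite maps with parabolic orbifold. Their postcritical sets have at most four points, so they form a constructible set defined over $\Q$.

\subsection{The equilibrium measure}
The equilibrium measure $\mu_f=\omega+dd^cu_f$ is a probability measure with $f^*\mu_f=d\cdot\mu_f$. The potential $u_f$ is H\"older continuous. Locally in $f$, it can be chosen to vary continuously in the sup norm, with uniform H\"older constants \cite{DS}. In particular there is an $\alpha>0$ such that
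\begin{equation}\label{holder}
\mu_f(\text{a disk of radius }r)=O(r^\alpha).
\end{equation}
Averaging $u_f$ over small rotations gives, for $0<\epsilon\leq1/2$, a smooth function $u_f^\epsilon$ with
\begin{equation}\label{smooth}
|u_f^\epsilon-u_f|\leq\epsilon,\qquad \|u_f^\epsilon\|_{C^3}\leq\epsilon^{-A_0},\qquad \omega+dd^cu_f^\epsilon=\kappa_f\,\omega,\quad\kappa_f\geq0.
\end{equation}
We take $A_0\geq1$. The function $\kappa_f$ depends on $\epsilon$.

The following is what Zdunik establishes in the proof of \cite[Theorem 1]{zdunik}.

\begin{theorem}[Zdunik]\label{zd}
If $\log f^\#-\mu_f(\log f^\#)=w\circ f-w$ for some $w\in L^2(\mu_f)$, then $f$ is exceptional.
\end{theorem}

For $0\leq\eta\leq1$ put
\[\ell_{f,\eta}=\tfrac12\log\big((f^\#)^2+\eta^2\big),\qquad \phi_{f,\eta}=\ell_{f,\eta}-\mu_f(\ell_{f,\eta}),\]
and for $j\in\Z$ put $c_j(\eta)=\mu_f\big(\phi_{f,\eta}\cdot\phi_{f,\eta}\circ f^{|j|}\big)$.

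\begin{lemma}\label{variance}
As $\eta\to0$ and $J\to\infty$, the sum $\sum_{|j|\leq J}c_j(\eta)$ tends to a limit. The limit is nonzero if $f$ is not exceptional.
\end{lemma}
\begin{proof}
We use the mixing argument of \cite{DS}. Let $w$ be a difference of quasi-subharmonic functions with $\mu_f(w)=0$. Up to a constant, $w$ is the integral against $dd^cw$ of the logarithm of the squared chordal distance. By \eqref{holder} these logarithms are uniformly bounded in $L^2(\mu_f)$. So the $L^2(\mu_f)$ norm of $w$ is at most a constant times the total variation of $dd^cw$.

We have $dd^c\log f^\#\geq-C\omega$ for some $C>0$, and therefore $dd^c\ell_{f,\eta}\geq-C\omega$ for all $\eta$. The function $w_j=d^{-j}(f^j)_*\phi_{f,\eta}$ has mean zero, and $dd^cw_j$ has total variation at most $2Cd^{-j}$. For $j\geq 0$ we have $c_j(\eta)=\mu_f(w_jw_0)$, so $c_j(\eta)=O(d^{-|j|})$ uniformly in $\eta$. Also $\phi_{f,\eta}\to\phi_{f,0}$ in $L^2(\mu_f)$. Thus the limit exists and equals $\sum_jc_j(0)$.

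Suppose it is zero, and let $S_n=\sum_{j<n}\phi_{f,0}\circ f^j$. Then $\mu_f(S_n^2)=\sum_{|j|<n}(n-|j|)c_j(0)$ is bounded. A weak limit point $w$ of the Ces\`aro means of $-S_n$ satisfies $\phi_{f,0}=w\circ f-w$, and Theorem \ref{zd} applies.
\end{proof}

\subsection{Correspondences}
Let $f,g$ be complex maps of the same degree $d$. Let $Y\subset X$ be a non-fibral curve, and let $a$ and $b$ be the degrees of $\pi_1$ and $\pi_2$ on $Y$. Then $\tilde Y(\C)$ carries the two probability measures
\[\mu_{Y,1}=\frac1a\,\pi_1^*\mu_f,\qquad\mu_{Y,2}=\frac1b\,\pi_2^*\mu_g.\]

\begin{lemma}\label{periodiccurve}
If $Y$ is irreducible and periodic under $f\times g$, then $\mu_{Y,1}=\mu_{Y,2}$.
\end{lemma}
\begin{proof}
If the period is $q$, then $(f\times g)^q$ induces a self-map $h$ of $\tilde Y$, and $h^*$ multiplies both measures by $d^q$. Their difference is $dd^cw$ with $w$ continuous, so $w\circ h-d^qw$ is constant. Comparing oscillations shows that $w$ is constant.
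\end{proof}

In the other direction we use the following special case of the local rigidity theorem of \cite{JXloc}, which strengthens a theorem of Dujardin, Favre and Gauthier \cite{DFG}.

\begin{theorem}[Ji--Xie]\label{JX}
Let $f,g$ be non-exceptional, let $U$ be a disk meeting the Julia set of $f$, and let $\sigma:U\to\P^1(\C)$ be an injective holomorphic map such that $\sigma^*\mu_g$ is a positive multiple of $\mu_f|_U$. Then the graph of $\sigma$ lies in an irreducible algebraic curve which is preperiodic under $f^i\times g^j$ for some $i,j\geq1$.
\end{theorem}

Some image of this curve is periodic and still dominates both factors. Computing the degree of the return map through each projection gives $i=j$, because $\deg f=\deg g$. So $f$ and $g$ are intertwined.

We will also need to control the branches of a curve in terms of its degree alone.

\begin{lemma}\label{sheets}
For a non-fibral curve $Y$ of degree at most $k$, there is a set $\Sigma\subset\P^1(\C)$ of at most $5k^2$ points with the following property. Suppose that $r\leq1$ and that the disk $|z|<2r$ in a unitary coordinate misses $\Sigma$. Then over this disk $Y$ is a disjoint union of $a$ graphs of holomorphic maps to $\P^1(\C)$. On $|z|\leq r$ their first and second derivatives are $O(r^{-1})$ and $O(r^{-2})$, with absolute constants.
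\end{lemma}
\begin{proof}
Let $\Sigma$ consist of the at most $2(a-1)b$ points over which $Y$ has fewer than $a$ points, and the at most $3b$ points over which $Y$ meets $\pi_2^{-1}\{0,1,\infty\}$. The branches omit three values, so the bounds follow from Montel's theorem after rescaling the disk.
\end{proof}

\subsection{Canonical metrics}\label{metrics}
Suppose now that $f$ and $g$ have degree $d$ and are defined over a totally imaginary number field $K\subset\C$. Let $v_0$ be the place given by the inclusion, and let $n_v$ denote the local degrees. Choose a homogeneous lift $F$ of $f$ over $K$, and put
\[G_{f,v}(\mathbf x)=\lim_{i\to\infty}d^{-i}\log|F^i(\mathbf x)|_v,\]
where $|\cdot|_v$ is the maximum norm on $\bar K_v^2$. Then $G_{f,v}\circ F=d\cdot G_{f,v}$, and $G_{f,v}$ differs from $\log|\cdot|_v$ by at most a constant $\gamma_v$ which is zero for almost all $v$ \cite[\S5.9]{silverman}. We choose the $\gamma_v$ so that the same holds for $g$, and we take $u_f=2G_{f,v_0}-\log(|x_0|^2+|x_1|^2)$.

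A section $s$ of $\O(m,m')$ on $X$ has the pointwise norms
\[|s|_v=|s(\mathbf x,\mathbf y)|_v\,e^{-mG_{f,v}(\mathbf x)-m'G_{g,v}(\mathbf y)}.\]
For an algebraic point $P$, let $\nu_P$ be the uniform probability measure on its $G_K$-orbit. If $s$ is defined over $K$ and $P$ is preperiodic with $s(P)\neq0$, the product formula and the vanishing of the canonical heights give
\begin{equation}\label{product}
\sum_vn_v\,\nu_P(\log|s|_v)=0.
\end{equation}
The next lemma is a variant of a construction of Baker \cite{baker}.

\begin{lemma}\label{basis}
If $m=d^J-1$, then $H^0(\P^1_K,\O(m))$ has a basis of forms $e$ such that $|e(\mathbf x)|_v\leq e^{\gamma_v(d-1)J+mG_{f,v}(\mathbf x)}$ for all $v$ and $\mathbf x$.
\end{lemma}
\begin{proof}
Write $F^i=(P_i,Q_i)$, and take the products $\prod_{0\leq i<J}P_i^{a_i}Q_i^{d-1-a_i}$ with $0\leq a_i<d$. The bound follows from $\log|F^i(\mathbf x)|_v\leq\gamma_v+d^iG_{f,v}(\mathbf x)$. The bundle $f_*\O(d-1)$ is trivial, since its twist $f_*\O(-1)$ has no cohomology. Hence
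\[H^0(\O(d-1))\otimes F^*H^0(\O(l))\to H^0(\O(dl+d-1))\]
is an isomorphism for all $l\geq0$, and the products form a basis by induction on $J$.
\end{proof}

\section{Ramification of periodic points}\label{ramsect}

\subsection{Inertia near a fixed point}
Let $p$ be an odd prime, let $v$ be the valuation of $\bar\Q_p$ with $v(p)=1$, and let $I$ be the inertia group of $\Q_p$. Congruences are taken modulo the maximal ideal of $v$. Let $h\in\Q_p(z)$ have degree at least $2$, and assume:
\begin{enumerate}
\item[(i)] $h$ has good reduction;
\item[(ii)] its fixed points are $\Q_p$-rational, and distinct fixed points have distinct reductions;
\item[(iii)] the multiplier $\lambda_x$ of each fixed point $x$ is zero or a unit;
\item[(iv)] no cycle of $h$ has as its multiplier a root of unity of order divisible by $p$.
\end{enumerate}
Let $W(h)$ be the set of periodic points $w$ whose period is divisible by $p$ but not by $p^2$, and which satisfy $h(w)\in I\cdot w$. This set is defined purely in terms of the dynatomic representation. The next proposition is in the spirit of Lubin's study of $p$-adic power series \cite{lubin}.

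\begin{prop}\label{inertia}
Reduction gives a bijection between the $I$-orbits in $W(h)$ and the fixed points $x$ of $h$ with $\lambda_x\neq0$. If the orbit corresponding to $x$ has $D$ elements, $w$ is one of them, and $\tau\in I$ satisfies $\tau(w)=h(w)$, then
\[\lambda_x\equiv\tau(p^{1/D})/p^{1/D}.\]
\end{prop}
\begin{proof}
Inertia acts trivially on the residue field, so the reduction of a point of $W(h)$ is fixed by the reduction of $h$. By (i) and (ii) it is the reduction of a unique fixed point $x$. We may therefore work in one residue disk. After a change of coordinate over $\Z_p$ we have $x=0$ and $h(z)=\lambda z+\cdots\in\Z_p[[z]]$. If $\lambda=0$, then $v(h(z))>v(z)$ on the punctured disk, which therefore contains no periodic point.

Suppose that $\lambda$ is a unit, of order $r$ modulo $p$. By \cite[Theorem 1.1]{MorSil}, a periodic point in the disk has period $1$ or $rp^e$ with $e\geq0$. Put $H=h^r$. The points of the disk whose period is divisible by $p$ exactly once are thus the points of exact period $p$ for $H$. Consider
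\[Q(z)=\frac{H^p(z)-z}{H(z)-z}=\sum_{i=0}^{p-1}\frac{H^i(H(z))-H^i(z)}{H(z)-z}\in\Z_p[[z]].\]
At a fixed point of $H$ with multiplier $\xi$, the value of $Q$ is $1+\xi+\dots+\xi^{p-1}$. This is nonzero by (iv). Hence the zeros of $Q$ in the disk are exactly the points of exact period $p$ for $H$. In particular $h$ permutes them.

At the origin $\xi=\lambda^r\in1+p\Z_p$, so $v(Q(0))=1$. The reduction of $Q$ is nonzero, since the reduction of $H^p$ has degree greater than $1$. By Weierstrass preparation, $Q$ is a unit times an Eisenstein polynomial of some degree $D\geq1$. Its zeros form a single $I$-orbit of $D$ points, each of valuation $1/D$. As this orbit is stable under $h$, it is the intersection of $W(h)$ with the disk.

Finally, if $\tau(w)=h(w)$ then $\tau(w)/w\equiv\lambda$. The element $w/p^{1/D}$ is a unit, so it is congruent to its image under $\tau$. This gives the formula.
\end{proof}

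\subsection{Recovering the multipliers}
We use Cassels' embedding theorem \cite{cassels}. It states that for a finitely generated field $K$ of characteristic $0$ and a finite subset of $K^\times$, there are infinitely many primes $p$ for which some embedding $K\to\Q_p$ takes the subset into $\Z_p^\times$.

\begin{proof}[Proof of Theorem \ref{galois}]
The bijection $\iota$ matches the fixed points of $f^n$ with those of $g^n$ for every $n$. Counting them for large $n$ gives $\deg f=\deg g=d$.

Now fix $n$. The hypothesis survives a finite extension of $K$, so we may assume that all fixed points of $f^n$ and $g^n$ are $K$-rational. There are only finitely many parabolic cycles, so (iv) holds for both maps when $p$ is large. By Cassels' theorem we can embed $K$ in some $\Q_p$ so that $f^n$ and $g^n$ satisfy (i)--(iv), and so that distinct elements of $\Lambda_n(f)\cup\Lambda_n(g)$ stay distinct modulo $p$. Extend the embedding to $\bar K$. Then $I$ acts on the periodic points through $G_K$.

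The bijection $\iota$ carries $W(f^n)$ to $W(g^n)$. It preserves the size of each $I$-orbit, and $\tau(w)=f^n(w)$ implies $\tau(\iota w)=g^n(\iota w)$. By Proposition \ref{inertia}, the fixed points of $f^n$ and of $g^n$ with nonzero multiplier are matched so that the multipliers are congruent, and hence equal. The two maps have the same number of distinct fixed points, so they also have the same number with multiplier $0$. Thus every value other than $1$ occurs equally often in $\Lambda_n(f)$ and $\Lambda_n(g)$. Both multisets have $d^n+1$ entries, so they coincide.
\end{proof}

\section{Volume estimates}\label{volsect}
In this section and the next we keep the notation of Section \ref{metrics}. A section which is unusually small on a region cannot be nonzero at a preperiodic point having too many conjugates there, because of \eqref{product}. We produce such sections with Minkowski's theorem.

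\subsection{Small sections}
Let $e_1,\dots,e_N$ be a basis of $H^0(X_K,\O(m,m'))$, and let $L\geq\log2N$ be such that $|e_i|_v\leq e^{\gamma_vL}$ everywhere, for all $i$ and $v$. Let $|\cdot|'$ be a smooth metric on $\O(m,m')$ over $X(\C)$ whose ratio to $|\cdot|_{v_0}$ lies between $e^{-L}$ and $e^L$.

Let $\Omega$ be either $X(\C)$ or $\tilde Y(\C)$ for a curve $Y$ over $K$. In the second case we regard the smooth points of $Y$ as points of $\Omega$, and we consider no other algebraic points. Let $dV$ be a measure on $\Omega$ of mass at most $N$, and let $\Psi\geq0$ be a continuous function on $\Omega$. For $0\leq t\leq1$ and a complex section $s=\sum\alpha_ie_i$, define
\[\|s\|_t^2=\sum_i|\alpha_i|^2+\int_\Omega|s|'^{\,2}e^{2t\Psi}\,dV,\qquad B_t=\sup_{s\neq0}\frac{|s|'^{\,2}e^{2t\Psi}}{\|s\|_t^2}.\]
The Bergman function $B_t$ controls the variation of the volume of the unit ball, as in \cite{yuan,BB}.

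\begin{lemma}\label{small}
Let $B$ be a continuous function on $\Omega$ with $0\leq B\leq e^L$, such that $B_t\leq B$ on the support of $\Psi$ for all $t$. Then there is a nonzero section $s$ over $K$ such that every preperiodic point $P\in\Omega$ with $s(P)\neq0$ satisfies
\[\nu_P(\Psi)\leq\frac1N\int_\Omega\Psi B\,dV+O(L).\]
\end{lemma}
\begin{proof}
Let $\Delta_t$ be the Gram determinant of the $e_i$ for $\|\cdot\|_t$. Hadamard's inequality gives $\log\Delta_0=O(NL)$. If $s_1,\dots,s_N$ is an orthonormal basis for $\|\cdot\|_t$, then $B_t=\sum|s_i|'^{\,2}e^{2t\Psi}$. Hence $\frac{d}{dt}\log\Delta_t=2\int\Psi B_t\,dV$, and
\[\frac{\log\Delta_1}{2N}\leq\frac1N\int_\Omega\Psi B\,dV+O(L).\]

The ball $\|s\|_1\leq R$ has volume $\pi^NR^{2N}/(N!\,\Delta_1)$ in the coordinates $\alpha_i$. Apply Minkowski's theorem to the lattice $\O_K^N\subset\prod_{v\mid\infty}\C^N$. With $R=C\sqrt N\,\Delta_1^{1/2N}$, where $C$ depends only on $K$, we obtain a nonzero $s=\sum\alpha_ie_i$ with $\alpha_i\in\O_K$, with $\|s\|_1\leq R$, and with $|\alpha_i|_v\leq1$ at the archimedean places other than $v_0$.

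The places $v\neq v_0$ contribute at most $O(L)$ to \eqref{product}. At $v_0$ we have
\[\log|s|_{v_0}\leq\log R-\Psi+O(L)\]
on all of $\Omega$. On the support of $\Psi$ this follows from $B_1\leq e^L$, and elsewhere it follows from $\sum|\alpha_i|^2\leq R^2$. Now \eqref{product} gives $\nu_P(\Psi)\leq\log R+O(L)$.
\end{proof}

\subsection{A local bound}
To estimate $B_t$ we use a quantitative form of Berman's local Morse inequality \cite{berman}.

\begin{lemma}\label{local}
Let $l\in\{1,2\}$, let $0<\rho\leq\delta\leq1/2$, and suppose that $m\delta^2\rho^2\geq1$. Let $w$ be a continuous real function on the polydisk of radius $\rho$ in $\C^l$ with
\[w(z)\leq w(0)+\Re q(z)+m\sum_i\kappa_i|z_i|^2,\]
where $q$ is a polynomial vanishing at $0$ and each $\kappa_i\geq\delta$. Then every holomorphic function $h$ on the polydisk satisfies
\[|h(0)|^2e^{-w(0)}\leq(1+O(\delta))\prod_i(m\kappa_i)\int|h|^2e^{-w}\,\omega^{\otimes l}.\]
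\end{lemma}
\begin{proof}
Apply the submean inequality to $|he^{-q/2}|^2$. The integral is at least $|h(0)|^2e^{-w(0)}$ times the product over $i$ of
\[\int_{|z|<\rho}e^{-m\kappa_i|z|^2}\omega\geq\frac{1-e^{-m\kappa_i\rho^2}}{(1+\rho^2)^2\,m\kappa_i}.\]
The claim follows since $m\kappa_i\rho^2\geq1/\delta$.
\end{proof}

\section{Equidistribution estimates}\label{equisect}

\subsection{Equidistribution on $\P^1\times\P^1$}
Write $\mu=\mu_f\otimes\mu_g$. The first estimate is of the kind proved in greater generality by Yap \cite{yap}.

\begin{prop}\label{surface}
There is an $A$ with the following property. For every $C^2$ function $\Phi$ on $X(\C)$ and every $0<\delta\leq1/2$, there is a curve over $K$ of degree at most $\delta^{-A}$ outside which all preperiodic points $P$ satisfy
\[|\nu_P(\Phi)-\mu(\Phi)|\leq\delta\|\Phi\|.\]
\end{prop}
\begin{proof}
By scaling $\Phi$ and then considering $(1\pm\Phi)/2$, it suffices to prove $\nu_P(\Phi)\leq\mu(\Phi)+O(\delta)$ when $0\leq\Phi\leq1$, $\|\Phi\|\leq1$ and $\delta$ is small.

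Put $\epsilon=\delta^2$ and $\rho=\delta\epsilon^{A_0}$. Let $m=d^J-1$ be minimal with $m\delta^2\rho^2\geq1$, so that $m=\delta^{-O(1)}$ and $\log m=O(m\delta^2)$. We apply Lemma \ref{small} with $m'=m$, with the product of the bases of Lemma \ref{basis} for $f$ and $g$, and with
\[\Omega=X(\C),\qquad dV=\omega\otimes\omega,\qquad\Psi=m\delta\Phi.\]
The metric $|\cdot|'$ is obtained by replacing $u_f,u_g$ with $u_f^\epsilon,u_g^\epsilon$.

In unitary coordinates at a point $(x,y)$ we have $|s|'^{\,2}e^{2t\Psi}=|h|^2e^{-w}$, where $h$ is holomorphic and
\[w/m=\log(1+|z_1|^2)+u_f^\epsilon(z_1)+\log(1+|z_2|^2)+u_g^\epsilon(z_2)-2t\delta\Phi.\]
Expand the last term to first order and the others to second order. By \eqref{smooth} the remainders are $O(\delta|z|^2)$ on the polydisk of radius $\rho$. Lemma \ref{local} therefore shows that, for a constant $C\geq 1$,
\[B_t(x,y)\leq B(x,y):=(1+C\delta)\,m^2(\kappa_f(x)+C\delta)(\kappa_g(y)+C\delta).\]
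We have $B=m^{O(1)}$, so the hypotheses of Lemma \ref{small} hold with $L=O(m\delta^2)$. Since $N=(m+1)^2$,
\[\frac1N\int\Phi B\,dV\leq\int\Phi\,(\kappa_f\omega)\otimes(\kappa_g\omega)+O(\delta)=\mu(\Phi)+O(\delta).\]
The equality follows from \eqref{smooth} by integrating by parts in one variable at a time. Dividing the conclusion of Lemma \ref{small} by $m\delta$ gives the required bound outside the curve $s=0$.
\end{proof}

We recover a weak form of the theorem of Favre and Rivera-Letelier \cite{FRL}.

\begin{cor}\label{line}
For a $C^2$ function $\phi$ on $\P^1(\C)$ and $0<\delta\leq 1/2$, all but $\delta^{-A}$ of the preperiodic points $x$ of $f$ satisfy $|\nu_x(\phi)-\mu_f(\phi)|\leq\delta\|\phi\|$.
\end{cor}
\begin{proof}
Apply Proposition \ref{surface} to $\phi\circ\pi_1$. If the curve does not contain $\{x\}\times\P^1$, then some preperiodic point $(x,y)$ lies outside it.
\end{proof}

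\subsection{Equidistribution on curves}
It is important that the next estimate involves only the degree of the curve, and not its height.

\begin{prop}\label{curve}
There is an $A$ with the following property. Let $0<\delta\leq1/2$, let $Y$ be a $K$-irreducible non-fibral curve of degree at most $1/\delta$, and let $\Phi$ be a function on $\tilde Y(\C)$ with $\|\Phi\|<\infty$. Then all but $\delta^{-A}$ of the preperiodic points $P\in Y$ are smooth and satisfy
\[|\nu_P(\Phi)-\mu_{Y,i}(\Phi)|\leq\delta\|\Phi\|\qquad(i=1,2).\]
\end{prop}
\begin{proof}
There are $\delta^{-O(1)}$ singular points. By symmetry we take $i=1$. As before, it suffices to prove $\nu_P(\Phi)\leq\mu_{Y,1}(\Phi)+O(\delta)$ when $0\leq\Phi\leq1$, $\|\Phi\|\leq1$ and $\delta$ is small.

Let $\Sigma$ be the set of Lemma \ref{sheets}. By \eqref{holder} we can choose $r=\delta^{A_1}$ so that the $3r$-neighborhood of $\Sigma$ has $\mu_f$-measure at most $\delta$. Choose a smooth function $0\leq\chi\leq1$ on $\P^1(\C)$ which vanishes on the $2r$-neighborhood of $\Sigma$ and equals $1$ outside the $3r$-neighborhood, with first and second derivatives $O(r^{-1})$ and $O(r^{-2})$. Put $\Phi_0=(\chi\circ\pi_1)\Phi$. By Lemma \ref{sheets}, the $C^2$ norm of $\Phi_0$ on each branch of $Y$, as a function of the first coordinate, is $O(r^{-2})$.

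Apply Corollary \ref{line} to $1-\chi$, with $\delta r^2$ in place of $\delta$. Apart from $\delta^{-O(1)}$ points $P$, we get
\begin{equation}\label{cutoff}
\nu_P(\Phi)\leq\nu_P(\Phi_0)+O(\delta).
\end{equation}

Put $\epsilon=\delta^2r^2$ and $\rho=\delta\epsilon^{A_0}$, and let $m=d^J-1$ be minimal with $m\delta^2\rho^2\geq1$. Then $m=\delta^{-O(1)}$ and $a+\log m=O(m\epsilon)$, where $a\leq1/\delta$ is the degree of $\pi_1$ on $Y$. We apply Lemma \ref{small} with $m'=a-1$ and
\[\Omega=\tilde Y(\C),\qquad dV=\pi_1^*\omega,\qquad\Psi=m\delta r^2\Phi_0.\]
On the first factor we use the basis of Lemma \ref{basis} and the metric given by $u_f^\epsilon$. On the second we use the monomial basis and the Fubini--Study metric.

Consider a point in the support of $\Psi$ lying over $x$. Near it, $Y$ is the graph of a map $\sigma$ as in Lemma \ref{sheets}. In unitary coordinates on both factors, the weight of $|s|'^{\,2}e^{2t\Psi}$ is
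\[w=m\big(\log(1+|z|^2)+u_f^\epsilon(z)\big)+(a-1)\log(1+|\sigma(z)|^2)-2t\Psi.\]
On $|z|<\rho$ the last two terms have $C^2$ norm $O(ar^{-2}+m\delta)=O(m\delta)$. So Lemma \ref{local} gives
\[B_t\leq B:=(1+C\delta)\,m\,(\kappa_f\circ\pi_1+C\delta)\]
on the support of $\Psi$, and the hypotheses of Lemma \ref{small} hold with $L=O(m\epsilon)$. Since $N=(m+1)a$,
\[\frac1N\int\Phi_0B\,dV\leq\frac1a\int\Phi_0\,\pi_1^*(\kappa_f\omega)+O(\delta)=\mu_{Y,1}(\Phi_0)+O(\epsilon r^{-2}+\delta).\]
Dividing the conclusion of Lemma \ref{small} by $m\delta r^2$, we find $\nu_P(\Phi_0)\leq\mu_{Y,1}(\Phi)+O(\delta)$ whenever $s(P)\neq0$.

The equation of $Y$ is irreducible over $K$ and has degree $a$ in the second variable, while $s$ has degree $a-1$ in that variable. So they have no common factor, and $s$ has only $\delta^{-O(1)}$ zeros on $Y$. Together with \eqref{cutoff}, this proves the proposition.
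\end{proof}

\section{Preperiodic points on curves}\label{curvesect}
By Proposition \ref{curve}, the two measures on a curve with many preperiodic points are close to each other. We now show that this forces the maps to be intertwined.

\subsection{Rescaling}
We allow the maps to vary, since this will also let us pass from $\bar\Q$ to $\C$.

\begin{prop}\label{rescale}
Let $f,g$ be non-exceptional complex maps of degree $d$. Suppose that for $k$ in an unbounded set of integers we are given maps $f_k\to f$ and $g_k\to g$ of degree $d$, and non-fibral curves $Y_k$ of degree at most $k$. Suppose that the measures attached to $f_k$ and $g_k$ satisfy
\[|\mu_{Y_k,1}(\Phi)-\mu_{Y_k,2}(\Phi)|\leq\delta_k\|\Phi\|\]
for all $\Phi$, where $k^C\delta_k\to0$ for every $C$. Then $f$ and $g$ are intertwined.
\end{prop}
\begin{proof}
All constants below are uniform for large $k$. Let $\Sigma$ be the set of Lemma \ref{sheets} for $Y_k$. Choose $r=k^{-A_1}$ so that the $2r$-neighborhood of $\Sigma$ has $\mu_{f_k}$-measure at most $1/2$. Its complement is covered by $O(r^{-2})$ disks $|z|<r/4$, in unitary coordinates centered at points of the complement. One of these has measure at least $cr^2$, with $c>0$ a constant. We work in its coordinate, and let $\sigma$ be a branch of $Y_k$ over $|z|<2r$.

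Let $\phi$ be a $C^2$ function supported in $|z|\leq r$. Apply the hypothesis to the function on $\tilde Y_k(\C)$ which is $\phi\circ\pi_1$ on this branch and zero elsewhere. We get
\begin{equation}\label{onesheet}
\Big|\int\phi\,d\mu_{f_k}-\frac ab\int\phi\,d(\sigma^*\mu_{g_k})\Big|\leq k\delta_k\|\phi\|.
\end{equation}

Let $i$ be minimal with $d^ir^2\geq k^3$. Choose $j\geq0$ so that $\theta_k=(a/b)d^{i-j}$ lies in $[1/d,1]$. Then $i,j=O(\log k)$. Hence the map
\[H=(H_1,H_2)=(f_k^i,\ g_k^j\circ\sigma)\]
satisfies $|H'|\leq k^{O(1)}$ on $|z|\leq r$.

We also need a lower bound. Let $R$ be the maximum of $|H'|$ on $|z|\leq r/2$, and let $\beta$ be a standard cutoff which is $1$ on $|z|\leq r/4$ and supported in $|z|\leq r/2$. Since $H_1^*\mu_{f_k}=d^i\mu_{f_k}$,
\[ck^3\leq\int\beta\,H_1^*\omega+\int(u_{f_k}\circ H_1)\,dd^c\beta=O(R^2r^2+1).\]
So $Rr\geq k$ for large $k$.

Now we use Brody's reparametrization \cite{brody}. Let $z_k$ maximize $(r-|z|)|H'(z)|$ on $|z|\leq r$, and put $\rho_k=1/|H'(z_k)|$. Then $\rho_k\geq k^{-O(1)}$ and $(r-|z_k|)/\rho_k\geq k/2$. The maps $\zeta\mapsto H(z_k+\rho_k\zeta)$ have derivative of norm $1$ at the origin and of norm at most $2$ on $|\zeta|\leq k/4$. Along a subsequence they converge locally uniformly to a nonconstant map $(h_1,h_2):\C\to X(\C)$, and $\theta_k\to\theta>0$.

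Let $\psi$ be smooth with compact support in $\C$. Apply \eqref{onesheet} to $\phi(z)=\psi((z-z_k)/\rho_k)$ and multiply by $d^i$. The result is
\[\Big|\int\phi\,d(H_1^*\mu_{f_k})-\theta_k\int\phi\,d(H_2^*\mu_{g_k})\Big|\leq C_\psi\,k^{O(1)}\delta_k\longrightarrow0.\]
In the coordinate $\zeta$ the potentials converge locally uniformly, so $h_1^*\mu_f=\theta\,h_2^*\mu_g$.

One of $h_1,h_2$ is nonconstant, so this measure is nonzero by Picard's theorem. Hence both are nonconstant. The measure has no atoms, so its support contains a point where $h_1$ and $h_2$ are both locally invertible. Theorem \ref{JX} applies to $h_2\circ h_1^{-1}$ there.
\end{proof}

\subsection{A polynomial bound}

\begin{prop}\label{count}
Let $f,g$ and $K$ be as in Section \ref{metrics}. Suppose that $f$ and $g$ are non-exceptional and not intertwined. Then there is an $A$ such that, for all $k\geq2$, every non-fibral curve over $K$ of degree at most $k$ contains at most $k^A$ preperiodic points.
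\end{prop}
\begin{proof}
A curve of degree at most $k$ has at most $2k$ components, so it suffices to treat $K$-irreducible curves. Suppose the claim fails. Then for every $l$ there are $k_l\geq2$ and such a curve of degree at most $k_l$ with more than $k_l^{l^2}$ preperiodic points. Put $k=k_l^l$. Then $k\to\infty$ with $l$, and the curve $Y$ has degree at most $k$ and more than $k^l$ preperiodic points.

Let $A$ be as in Proposition \ref{curve}, and put $\delta=k^{-l/A}$. For $l\geq A$ that proposition applies to $Y$. For each $\Phi$ it provides a point $P$ at which both of its inequalities hold, so $|\mu_{Y,1}(\Phi)-\mu_{Y,2}(\Phi)|\leq2\delta\|\Phi\|$. Proposition \ref{rescale}, with $f_k=f$ and $g_k=g$, shows that $f$ and $g$ are intertwined, a contradiction.
\end{proof}

\section{Proof of the Main Theorem}\label{mainsect}
By a \emph{matching} of period $n$ we mean a set of pairs $(x,y)\in\Fix(f^n)\times\Fix(g^n)$ such that $f^n$ has the same multiplier at $x$ as $g^n$ has at $y$, and such that no $x$ and no $y$ occurs twice.

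\begin{theorem}\label{overlap}
Let $f,g\in\bar\Q(z)$ be non-exceptional maps of degree $d\geq2$ which are not intertwined. Then there is an $A$ such that, for all $n\geq2$, every matching of period $n$ has at most $n^Ad^{n/2}$ elements.
\end{theorem}
\begin{proof}
Choose a totally imaginary field of definition $K$. We may assume that $n$ is large. Let $\eta=n^{-A_1}$ with $A_1\geq2$, and put $\phi=\phi_{f,\eta}$ and $\psi=\phi_{g,\eta}$. Let $\beta$ be a fixed smooth function with values in $[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put $\beta_f=\beta((f^\#)^2/\eta)$, and define $\beta_g$ in the same way. These functions are supported within distance $O(\eta^{1/2d})$ of the critical points. By \eqref{holder} we can fix $A_1$ so that $\mu_f(\beta_f)$ and $\mu_g(\beta_g)$ are at most $n^{-3}$. All four functions have $C^2$ norm $n^{O(1)}$. The functions $\ell_{f,\eta}$, $\ell_{g,\eta}$, $\phi$ and $\psi$ are bounded by $O(\log n)$.

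Apply Proposition \ref{surface} to the pair $(f,g)$ and to the pair $(f,f)$. Since $\phi$ and $\psi$ have mean zero, we obtain curves $Y$ and $Y'$ over $K$, of degree at most $k$ with $n\leq k\leq n^{O(1)}$, such that
\begin{align}
|\nu_P(\phi\otimes\psi)|&\leq n^{-2}\quad\text{for $P\notin Y$ preperiodic under $f\times g$},\label{fg}\\
|\nu_P(\phi\otimes\phi)|&\leq n^{-2}\quad\text{for $P\notin Y'$ preperiodic under $f\times f$}.\label{ff}
\end{align}
Let $J=\lfloor\log_dk\rfloor$. Call a pair $(x,y)$ in the matching \emph{good} if the following hold for every $x'$ in the cycle of $x$ and every $y'$ in the cycle of $y$:
\begin{enumerate}
\item[(a)] $(x',y')\notin Y$;
\item[(b)] $(x',f^j(x'))\notin Y'$ for $J<j\leq n/2$;
\item[(c)] $\nu_{x'}$ and $\mu_f$ differ by at most $n^{-3}$ on $\beta_f$, on $\phi$, and on $\phi\cdot\phi\circ f^j$ for $0\leq j\leq J$; and $\nu_{y'}$ and $\mu_g$ differ by at most $n^{-3}$ on $\beta_g$.
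\end{enumerate}

We count the pairs that are not good. A given $x'$ or $y'$ affects at most $n$ pairs.
\begin{enumerate}
\item The fibers contained in $Y$ account for at most $k$ values of $x'$ and $k$ values of $y'$. The rest of $Y$ contains $n^{O(1)}$ preperiodic points, by Proposition \ref{count}. So (a) fails for $n^{O(1)}$ pairs.
\item For $j>J$ the graph of $f^j$ is irreducible of degree $d^j>k$. It is therefore not contained in $Y'$, and meets it in at most $k(d^j+1)$ points. So (b) fails for at most $n^{O(1)}d^{n/2}$ pairs.
\item Since $J=O(\log n)$, the functions in (c) have norm $n^{O(1)}$. By Corollary \ref{line}, applied to $f$ and to $g$, condition (c) fails for $n^{O(1)}$ pairs.
\end{enumerate}
It remains to show that there is no good pair when $n$ is large.

Suppose that $(x,y)$ is good. Let $\E$ denote the average over its $G_K$-conjugates, which we again write as $(x,y)$, and put
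\[S=\sum_{j=0}^{n-1}\ell_{f,\eta}(f^j(x))-\sum_{j=0}^{n-1}\ell_{g,\eta}(g^j(y)).\]
For every conjugate the two multipliers agree, so $\prod_jf^\#(f^j(x))=\prod_jg^\#(g^j(y))$. By (c), outside a proportion $4n^{-2}$ of the conjugates all these factors are at least $\sqrt\eta$. Each term of $S$ then differs by at most $\eta/2$ from the logarithm of the corresponding factor, and so $|S|\leq n\eta$. For the remaining conjugates $S=O(n\log n)$. Hence
\begin{equation}\label{zero}
\E[\phi(x)S]=O\big(n^{-1}\log^2n\big).
\end{equation}

Now expand $S$. By (c) we have $|\E[\phi(x)]|\leq n^{-3}$, so subtracting the means of $\ell_{f,\eta}$ and $\ell_{g,\eta}$ changes the left side of \eqref{zero} by $O(1/n)$. By (a) and \eqref{fg}, the $n$ terms $\E[\phi(x)\psi(g^j(y))]$ also contribute $O(1/n)$. What is left is the sum of $\E[\phi(x)\phi(f^j(x))]$ over $j$ modulo $n$.

Choose representatives with $|j|\leq n/2$. The term with index $j$ equals $\nu_{x'}(\phi\cdot\phi\circ f^{|j|})$, where $x'=x$ if $j\geq0$ and $x'=f^{n+j}(x)$ if $j<0$. If $|j|>J$, it is at most $n^{-2}$ in absolute value by (b) and \eqref{ff}. If $|j|\leq J$, it is $c_j(\eta)+O(n^{-3})$ by (c). Therefore
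\[\E[\phi(x)S]=\sum_{|j|\leq J}c_j(\eta)+O(1/n).\]
As $n\to\infty$ we have $\eta\to0$ and $J\to\infty$, so by Lemma \ref{variance} the right side tends to a nonzero limit. This contradicts \eqref{zero}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{spectrum}]
Suppose first that $f$ and $g$ have algebraic coefficients. If $\Lambda_n(f)=\Lambda_n(g)$, the simple fixed points give a matching of period $n$ with $d^n+O(1)$ elements. As this happens for infinitely many $n$, Theorem \ref{overlap} shows that $f$ and $g$ are intertwined.

In general, let $T$ be the infinite set of $n$ with $\Lambda_n(f)=\Lambda_n(g)$. Consider all pairs of non-exceptional maps of degree $d$ whose multisets $\Lambda_n$ agree for every $n\in T$. By Section \ref{perpts} they form a constructible set defined over $\Q$, and the algebraic points of such a set are dense in it for the Euclidean topology. So $(f,g)$ is a limit of algebraic pairs in this set, and each of these is intertwined by the first case. On their periodic curves the two measures agree, by Lemma \ref{periodiccurve}. Index the pairs by increasing integers $k$ exceeding the degrees of these curves. Proposition \ref{rescale}, with $\delta_k=0$, shows that $f$ and $g$ are intertwined.
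\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Embed $\bar K$ in $\C$. By Theorems \ref{galois} and \ref{spectrum}, there is an irreducible non-fibral complex curve which is periodic under $f\times g$. The curves with these properties and with a given bidegree and period form a constructible set over $K$. It is nonempty, so it has a point over $\bar K$.
\end{proof}

Theorem \ref{galois} also transfers the known results on multipliers to dynatomic representations.

\begin{cor}
Let $K$ be a finitely generated field of characteristic $0$ and let $f\in K(z)$ have degree $d\geq2$. If $f$ is not a flexible Latt\`es map, then the maps $g\in K(z)$ which are not flexible Latt\`es and have the same dynatomic representation as $f$ lie in finitely many conjugacy classes over $\bar K$. If $d=2$, every map with the same dynatomic representation as $f$ is conjugate to $f$ over $\bar K$.
\end{cor}
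\begin{proof}
By Theorem \ref{galois} these maps have the same multipliers as $f$. The first claim is then McMullen's theorem \cite{mcmullen}. The second holds because $\Lambda_1$ determines a quadratic map up to conjugacy \cite{milnorquad}.
\end{proof}

\end{document}
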